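\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\spn}{\mathrm{span}}

\begin{document}
\title{Random Linear Codes are Hard for\\ Cutting Planes and Branch-and-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Decoding a random linear code, or equivalently solving a random system of parity equations with noise, is one of the basic hard problems of average-case complexity.
Cutting Planes is a demanding test for this problem, because on the standard integer program it can both count and carry out Gaussian elimination.
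We prove that Cutting Planes needs $2^{\Omega(\sqrt n)}$ lines to certify that a coset of a random binary code of length $n$ and constant rate has no vector of weight at most $pn$, for any constant $p>0$.
For branch-and-cut with arbitrary split disjunctions we prove a lower bound of $2^{\Omega(\sqrt n/\log n)}$.
Both bounds allow unbounded coefficients and semantic inferences.
We obtain similar bounds for random linear systems modulo an odd prime with $0/1$ unknowns.
\end{abstract}

\section{Introduction}

In the \emph{syndrome decoding} problem we are given a matrix $H\in\F_2^{r\times n}$, a vector $s\in \F_2^r$ and a number $p$, and we ask whether $Hx=s$ has a solution of Hamming weight at most $pn$.
The problem is NP-complete \cite{BMT}, and it is believed to be hard even when $H$ is uniformly random.
Random instances matter in several areas.
In coding theory they are the obstacle to using random linear codes, which meet the Gilbert--Varshamov bound but have no known efficient decoder.
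In learning theory and cryptography they appear as \emph{learning parity with noise} \cite{BFKL,Alekhnovich}.
The analogous problem modulo a larger prime $q$, still with $0/1$ unknowns, is that of inverting Ajtai's function \cite{Ajtai}.

When $p$ is small, a random instance has no solution, and we can ask how long a proof of this fact must be.
Lower bounds for linear equations are a familiar part of proof complexity.
For example, sum-of-squares needs linear degree to refute random parity equations \cite{Grigoriev,Schoenebeck}; see also \cite{KLM}.
Such bounds, however, do not depend on the noise.
They hold because the proof system cannot do Gaussian elimination, and they apply equally to instances that are easy to solve.
To learn something about decoding we need a proof system for which the noiseless problem is easy.

Cutting Planes \cite{CCT} is such a system.
It works with the integer program
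\begin{equation}\label{eq:sd}
  Hx-qy=s,\qquad 0\le x_i\le 1\quad(i\in[n]),\qquad \sum_{i=1}^n x_i\le \lfloor pn\rfloor,
\end{equation}
in the variables $x\in\Z^n$ and $y\in\Z^r$, where $q=2$ for binary codes.
By adding equations and rounding, it refutes any system that is inconsistent modulo $q$ in $O(r)$ lines.
For binary codes it also derives, in $O(n+r)$ lines, any inequality of the linear programming decoder of Feldman, Wainwright and Karger \cite{FWK}, for any codeword of the dual code.
Decoders based on integer programming search for such cuts \cite{Tanatmis}, and a solver that runs out of cuts can branch.
To our knowledge, no superpolynomial lower bound was known for refuting random instances of \eqref{eq:sd} by general cuts or by branching on general disjunctions.

We prove exponential lower bounds for the two methods combined.
For a random binary code of constant rate and any constant $p>0$, with high probability every Cutting Planes refutation of \eqref{eq:sd} has size $2^{\Omega(\sqrt n)}$, and every branch-and-cut refutation has size $2^{\Omega(\sqrt n/\log n)}$ (Theorem~\ref{thm:binary}).
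This holds for all syndromes $s$ at once.
It therefore applies also to the task of certifying that a decoder has found the lightest error.
The same bounds hold for refuting noisy parities with linearly many samples (Corollary~\ref{cor:lpn}).
For odd primes $q\le n^{1/2-\varepsilon}$ we get a bound of $2^{n^{\Omega(1)}}$ even without the weight constraint (Theorem~\ref{thm:odd}).

The proof splits the coordinates into many blocks, about $\sqrt n$ in the binary case, and follows the refutation on a product set of light vectors.
These vectors are not solutions, so they may violate derived lines.
We maintain that each line is \emph{safe}: it holds on all those vectors in the product set that satisfy some $t\approx\sqrt n$ parity checks of our choice.
A line derived from two safe lines holds once $2t+3$ checks are satisfied, and the main step brings this number back down to $t$.
We show that, after deleting an exponentially small part of each block, a halfspace either is excluded by $t$ checks or contains a product set in which \emph{any} $3t$ checks can be satisfied.
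A short refutation deletes too little to reach a contradiction.
The only property of $H$ that we use is that the blocks form a subspace design.

We expect the true complexity to be $2^{\Theta(n)}$, and we do not prove this.
Our results concern the integer program \eqref{eq:sd}.
They do not cover CNF encodings with auxiliary Boolean variables, or exponentially large moduli.

\subsection{Related Work}

Pudl\'ak \cite{Pudlak} proved the first exponential lower bound for unrestricted Cutting Planes, by interpolation.
Fleming, Pankratov, Pitassi and Robere \cite{FPPR}, and independently Hrube\v{s} and Pudl\'ak \cite{HP}, showed that one can divide the variables of an arbitrary CNF between two players and then argue about the resulting product set.
In this way they proved lower bounds for random $\Theta(\log n)$-CNFs.
Sokolov \cite{Sokolov} gave a direct proof of such bounds, and de Rezende et al.\ \cite{dREGJR} recently proved an average-case bound for the binary encoding of clique.
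Lower bounds for general branching, also known as Stabbing Planes \cite{SP}, were obtained by Fleming et al.\ \cite{FGIPRTW} for bounded coefficients and by Gl\"aser and Pfetsch \cite{GP} in general.
These apply to the clique--colouring formulas and to random $\Theta(\log n)$-CNFs.

The average-case results above rely on each constraint having few variables, whereas every nonzero combination of the equations in \eqref{eq:sd} has $\Omega(n)$ variables.
For equations over finite fields, the best-known results are in fact upper bounds.
Even their CNF encodings have quasipolynomial Cutting Planes refutations \cite{DT,FGIPRTW}.

Our proof borrows several ideas.
From \cite{FPPR,HP} we take the idea of imposing a partition on an instance that has no natural one.
Charging each line for a small set of deleted assignments is bottleneck counting, or the symmetric method of approximations \cite{HC,BU}.
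Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS} cover a two-party halfspace by structured rectangles after deleting a few rows and columns, and a multiparty version appears in \cite{GKMP}.
Lemma~\ref{lem:dichotomy} plays the same role here.
The closure operation of Lemma~\ref{lem:closure} goes back to \cite{ABRW}, and our version is closest to the closure of a set of linear forms in \cite{EGI}.
The recursion into the smaller branch of a tree is as in \cite{BW,FGIPRTW}.

\section{Definitions and Preliminaries}

Logarithms are binary, and $h$ is the binary entropy function.
Throughout, $q$ is a prime, and we identify $\F_q$ with $\{0,\dots,q-1\}$.
For $H\in\F_q^{r\times n}$, $s\in\F_q^r$ and $0<p\le1$, we write $\SD_q(H,s,p)$ for the system \eqref{eq:sd}, with each equation written as two inequalities.
A \emph{line} is a linear inequality in $(x,y)$ with integer coefficients of any size.

\begin{defn}\label{def:proof}
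A \emph{branch-and-cut refutation} of a system of lines is a rooted tree whose edges are labelled by lines.
A line is \emph{available} at a node $v$ if it belongs to the system or labels an edge on the path from the root to $v$.
Each node $v$ is of one of three kinds.
\begin{itemize}
\item An \emph{inference node} has one child. The label of its outgoing edge is implied, on all points of $\{0,1\}^n\times\Z^r$, by two lines available at $v$.
\item A \emph{branching node} has two children. Its outgoing edges are labelled $f\le c$ and $f\ge c+1$, where $f$ is a linear form in $(x,y)$ with integer coefficients and $c\in\Z$.
\item A \emph{leaf} has no children, and the line $0\ge1$ is available at it.
\end{itemize}
The \emph{size} is the number of nodes.
A refutation with no branching nodes is a \emph{(semantic) Cutting Planes refutation}.
\end{defn}

An available line may be used any number of times, so these Cutting Planes refutations are dag-like.
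The usual addition and division rules are special cases of the inference rule.
By Farkas' lemma and Carath\'eodory's theorem, an infeasible linear relaxation yields $0\ge1$ in $O(n+r)$ inferences.
Likewise, any split cut follows by one inference from two nonnegative combinations of available lines, one for each side of the split.
Hence a solver that uses linear programming, split cuts and general branching produces a refutation in our sense, with overhead $O(n+r)$ for each node and each cut.

We evaluate lines on Boolean vectors that need not solve the equations.
For $x\in\{0,1\}^n$ put $y(x)=(Hx-s)/q\in\mathbb{Q}^r$.
We say that $x$ \emph{obeys} a line if $(x,y(x))$ satisfies it, and that $x$ \emph{violates} the line otherwise.
A \emph{halfspace} is a subset of $\{0,1\}^n$ of the form $\{g>0\}$ or $\{g\ge0\}$, where $g$ is a real affine function.
The vectors that obey a given line form a halfspace, and so do those that violate it.

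A \emph{check} is a vector $u\in\F_q^r$, and $x$ \emph{passes} $u$ if $u^T(Hx-s)=0$ in $\F_q$.
We say that $x$ passes a subspace $U\subseteq\F_q^r$ if it passes every $u\in U$.
Each single step of a refutation is sound on the vectors that pass a few checks.

\begin{lem}\label{lem:sound}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose $L$ is inferred from $L_1$ and $L_2$. There is a subspace $U$ of dimension at most $3$ such that every $x$ that passes $U$ and violates $L$ also violates $L_1$ or $L_2$.
\item[(b)] For each branching node there is a check $u$ such that every $x$ that passes $u$ obeys one of the two outgoing labels.
\end{enumerate}
\end{lem}
\begin{proof}
If $w\in\Z^r$ and $x$ passes $w \bmod q$, then $w^Ty(x)$ is an integer.
For (b), take $w$ to be the vector of coefficients of $y$ in $f$.

For (a), let $W$ be the real span of the vectors of coefficients of $y$ in the three lines.
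Let $w_1,\dots,w_k$, with $k\le3$, be a basis of the lattice $W\cap\Z^r$, and let $U$ be spanned by the vectors $w_i\bmod q$.
Suppose that $x$ passes $U$.
The $w_i$ extend to a basis of $\Z^r$, so there is a $y'\in\Z^r$ with $w_i^Ty'=w_i^Ty(x)$ for all $i$.
Each of the three lines has the same truth value at $(x,y')$ as at $(x,y(x))$, and the inference is sound at $(x,y')$.
\end{proof}

We will also use the defect form of Rado's theorem.

\begin{thm}[\cite{Rado,Perfect}]\label{thm:rado}
Let $E_1,\dots,E_K$ be finite subsets of a vector space.
Suppose that for every $J\subseteq[K]$,
\[
  \dim\spn\Big(\bigcup_{j\in J}E_j\Big)+K-|J|\ge m.
\]
Then there are distinct indices $j_1,\dots,j_m$ and linearly independent vectors $e_1\in E_{j_1},\dots,e_m\in E_{j_m}$.
\end{thm}

\subsection{Boxes and Subspace Designs}

Fix a partition of $[n]$ into $K$ \emph{blocks}, of sizes $n_1,\dots,n_K$.
From now on $x_j\in\{0,1\}^{n_j}$ denotes the part of $x$ in block $j$, and $H_j$ denotes the corresponding $r\times n_j$ submatrix of $H$.
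For a subspace $U\subseteq\F_q^r$ we write $U^TH_j=\{u^TH_j:u\in U\}$.

\begin{defn}\label{def:design}
The matrix $H$ is a \emph{$(\delta,t)$-design} if every subspace $U\subseteq\F_q^r$ of dimension at most $t$ satisfies
\[
  \sum_{j=1}^K\dim (U^TH_j)\ \ge\ \delta K\dim U.
\]
\end{defn}

Equivalently, the left kernels of the matrices $H_j$ form a subspace design in the sense of Guruswami and Xing \cite{GX}.

\begin{defn}
A \emph{box} is a set $B=B_1\times\dots\times B_K$ with nonempty \emph{sides} $B_j\subseteq\{0,1\}^{n_j}$.
The \emph{support} of a check $u$ on $B$ is
\[
  \supp_B(u)=\{j: \text{the map } x_j\mapsto u^TH_jx_j\in\F_q \text{ is not constant on } B_j\}.
\]
For a subspace $U$, let $\supp_B(U)=\bigcup_{u\in U}\supp_B(u)$.
We write $\Gamma(B)$ for the subspace of checks with empty support on $B$.
\end{defn}

Supports depend only on the affine hulls of the sides over $\F_q$.
They can only shrink when the box shrinks.

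We measure subsets of $\{0,1\}^{n_j}$ by the distribution $\mu$ in which the bits are independent and each equals $1$ with probability $p/2$.

\begin{fact}\label{fact:codim}
If $T\subseteq\{0,1\}^{n_j}$ lies in an affine subspace of $\F_q^{n_j}$ of codimension $k$, then $\mu(T)\le(1-p/2)^k\le2^{-pk/2}$.
\end{fact}
\begin{proof}
On the subspace, some $k$ coordinates are determined by the others.
Each of them takes any given value with probability at most $1-p/2$.
\end{proof}

\section{Relating Proofs and Boxes}

In this section we prove a lower bound for every design.
Put $R=1$ if $q=2$, and $R=\lceil q^2\ln(6qn)\rceil$ otherwise.
Since $\cos(\pi/2)=0$ and $\cos(\pi/q)\le e^{-1/q^2}$, in both cases
\begin{equation}\label{eq:R}
  \sum_{a=1}^{q-1}|\cos(\pi a/q)|^R\le\frac1{6n}.
\end{equation}

\begin{thm}\label{thm:main}
Let $0<p,\delta\le1$, and let $t$ be an integer with $3\le t\le n$.
Suppose that $H$ is a $(\delta,t)$-design for a partition into $K\ge16Rt/\delta$ blocks, each of size at least $16/p^2$.
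Then for every $s$, any branch-and-cut refutation of $\SD_q(H,s,p)$ with size $S$ and with $\ell$ leaves satisfies
\[
  S\,(n+1)^{1+\log\ell}\ \ge\ \frac p8\cdot 2^{p\delta t/8}.
\]
\end{thm}

For the rest of the section we assume the hypotheses of the theorem, and we set
\[
  D=\delta K/4\ \ge\ 4Rt,\qquad\qquad \theta=2^{-p\delta t/8}.
\]

\subsection{Free Boxes}

We begin with a condition under which any $3t$ checks can be passed inside a box.

\begin{defn}\label{def:free}
A box $B$ is \emph{free} if
\begin{enumerate}
\item[(F1)] the points of $B$ pass $\Gamma(B)$, and
\item[(F2)] $|\supp_B(U)|\ge R\dim U$ for every subspace $U$ with $\dim U\le3t$ and $U\cap\Gamma(B)=\{0\}$.
\end{enumerate}
\end{defn}

A check in $\Gamma(B)$ has the same value at all points of $B$, so it is enough to verify (F1) at one point.

\begin{lem}\label{lem:solve}
If $B$ is free and $\dim U\le3t$, then some point of $B$ passes $U$.
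\end{lem}
\begin{proof}
By (F1) we may replace $U$ by a complement of $U\cap\Gamma(B)$ in $U$.
So assume that $U\cap\Gamma(B)=\{0\}$, and let $k=\dim U$.
Let $\Delta_j$ be the subset of the dual space $U^*$ consisting of the maps
\[
  u\mapsto u^TH_j(x_j'-x_j),\qquad x_j,x_j'\in B_j.
\]
For $J\subseteq[K]$, let $k_J$ be the dimension of the span of $\bigcup_{j\in J}\Delta_j$.
The annihilator of this span is a subspace of $U$ of dimension $k-k_J$, and its support misses $J$.
By (F2), $K-|J|\ge R(k-k_J)$.

In the direct sum of $R$ copies of $U^*$, let $E_j$ be the union of the $R$ copies of $\Delta_j$.
The span of $\bigcup_{j\in J}E_j$ has dimension $Rk_J$, so Theorem~\ref{thm:rado} applies with $m=Rk$.
Each of the resulting $Rk$ independent vectors lies in one copy of $U^*$, so each copy receives exactly $k$ of them.
We obtain disjoint sets of blocks $J_1,\dots,J_R$ and elements $d_j\in\Delta_j$ such that $(d_j)_{j\in J_i}$ is a basis of $U^*$ for every $i$.

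Choose a random point $X\in B$ as follows.
For $j\in J_1\cup\dots\cup J_R$, let $X_j$ be one of the two points that define $d_j$, uniformly and independently.
On the other blocks, fix $X_j\in B_j$ arbitrarily.
We finish with a character sum, as in the study of additive bases \cite{ALM}.
Let $\omega=e^{2\pi \mathrm{i}/q}$ and $\phi_i(u)=\prod_{j\in J_i}|\cos(\pi d_j(u)/q)|$.
Then
\[
  q^k\Pr[X\text{ passes }U]
  =\sum_{u\in U}\mathbb{E}\,\omega^{u^T(HX-s)}
  \ \ge\ 1-\sum_{u\ne0}\prod_{i=1}^R\phi_i(u)
  \ \ge\ 1-\frac1R\sum_{i=1}^R\sum_{u\ne0}\phi_i(u)^R,
\]
where the last step is the AM--GM inequality.
The map $u\mapsto(d_j(u))_{j\in J_i}$ is a linear bijection from $U$ to $\F_q^k$.
So by \eqref{eq:R} and $k\le3n$,
\[
  \sum_{u\ne0}\phi_i(u)^R\le\Big(1+\frac1{6n}\Big)^k-1\le e^{1/2}-1<1.
\]
Hence $X$ passes $U$ with positive probability.
\end{proof}

What can prevent a box from being free are the checks of small support.
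Define
\[
  Z(B)=\spn\{u:|\supp_B(u)|\le D\}.
\]
If $C\subseteq B$ then $Z(B)\subseteq Z(C)$.
The design property shows that this space is small whenever most sides are large.

\begin{lem}\label{lem:rank}
If all but at most $D$ sides of $B$ have measure at least $\theta$, then $\dim Z(B)<t$.
\end{lem}
\begin{proof}
Otherwise there are linearly independent checks $u_1,\dots,u_t$, each with support of size at most $D$.
Let $U$ be their span.
If $\mu(B_j)\ge\theta$, then by Fact~\ref{fact:codim} the linear forms that are constant on $B_j$ make up a space of dimension at most $\delta t/4$.
For such a block,
\[
  \dim (U^TH_j)\le\delta t/4+|\{i: j\in\supp_B(u_i)\}|.
\]
For each of the other blocks, $\dim(U^TH_j)\le t$.
Summing over all blocks gives
\[
  \sum_j\dim (U^TH_j)\le K\delta t/4+tD+Dt=\tfrac34\,\delta Kt,
\]
which contradicts Definition~\ref{def:design}.
\end{proof}

We need boxes that stay free when a few points are deleted from their sides.

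\begin{defn}\label{def:robust}
A nonempty set $T\subseteq\{0,1\}^{n_j}$ is \emph{$\tau$-robust} if every $T'\subseteq T$ with $\mu(T\setminus T')\le\tau$ has the same affine hull over $\F_q$ as $T$.
A \emph{$\tau$-state} is a pair $(B,I)$, where $B$ is a free box and $I\subseteq[K]$, such that
\begin{itemize}
\item $B_j$ is a single point for $j\in I$, and $B_j$ is $\tau$-robust for $j\notin I$;
\item $|I|\le R\dim\Gamma(B)\le Rt$.
\end{itemize}
\end{defn}

The empty set has empty affine hull, so a $\tau$-robust set has measure greater than $\tau$.
The next lemma turns a box with robust sides into a state, provided that one of its points passes all the checks of small support.

\begin{lem}\label{lem:closure}
Let $(B^0,I^0)$ be a $\tau^0$-state for some $\tau^0$, and let $\tau\ge\theta$.
Let $B\subseteq B^0$ be a box whose sides outside $I^0$ are $\tau$-robust.
If some $x\in B$ passes $Z(B)$, then there is a $\tau$-state $(B^*,I)$ with $B^*\subseteq B$.
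\end{lem}
\begin{proof}
For $J\subseteq[K]$, let $\Gamma_J=\{u:\supp_B(u)\subseteq J\}$.
Note that $|I^0|\le Rt\le D$.
Among the sets $J\supseteq I^0$ with $|J|\le D$, let $I$ maximize
\[
  \psi(J)=R\dim\Gamma_J-|J|.
\]
Obtain $B^*$ from $B$ by replacing $B_j$ with $\{x_j\}$ for each $j\in I$.
Then $\supp_{B^*}(u)=\supp_B(u)\setminus I$ for every $u$, and so $\Gamma(B^*)=\Gamma_I$.

Since $|I|\le D$, we have $\Gamma_I\subseteq Z(B)$.
Thus the point $x\in B^*$ passes $\Gamma(B^*)$, which gives (F1), and Lemma~\ref{lem:rank} gives $\dim\Gamma_I<t$.
Since $\Gamma_{I^0}\supseteq\Gamma(B^0)$, we have $\psi(I)\ge\psi(I^0)\ge0$.
Hence $|I|\le R\dim\Gamma(B^*)\le Rt$.

Finally, suppose that (F2) fails for $B^*$ and a subspace $U$, and let $J=I\cup\supp_{B^*}(U)$.
Then
\[
  |J|<|I|+R\dim U\le4Rt\le D,
\]
and $\Gamma_J\supseteq\Gamma_I\oplus U$.
So $\psi(J)>\psi(I)$, contrary to the choice of $I$.
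\end{proof}

\subsection{Halfspaces}

A halfspace orders the points of each block.
We first show that almost every point belongs to a robust set lying entirely above it in this order.

\begin{lem}\label{lem:core}
Let $T\subseteq\{0,1\}^{n_j}$, let $g:T\to\mathbb{R}$, and let $\tau>0$.
For $z\in T$, let $\core(z)$ be the union of all $\tau$-robust subsets of $\{z'\in T:g(z')\ge g(z)\}$.
Let $T'=\{z\in T:z\in\core(z)\}$.
Then $\mu(T\setminus T')\le(n+1)\tau$.
Moreover, the sets $\core(z)$ with $z\in T'$ are $\tau$-robust and form a chain under inclusion.
\end{lem}
\begin{proof}
A nonempty union of $\tau$-robust sets is $\tau$-robust, since deleting measure at most $\tau$ preserves the affine hull of each of them.
Also, $\core(z)$ can only grow as $g(z)$ decreases.
This proves the second assertion.

Next, every set $X$ with $\mu(X)>(n+1)\tau$ contains a $\tau$-robust set.
Indeed, as long as the current set is not robust, we can lower the dimension of its affine hull by deleting measure at most $\tau$.
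This can happen at most $n+1$ times, so the set never becomes empty and the process ends at a robust set.

Now suppose that $\mu(T\setminus T')>(n+1)\tau$.
Take a $\tau$-robust set $Y\subseteq T\setminus T'$, and let $z$ minimize $g$ on $Y$.
Then $z\in Y\subseteq\core(z)$, so $z\in T'$, a contradiction.
\end{proof}

The next lemma is the main step.
The chain property is what allows a single space of checks to serve for the whole halfspace.

\begin{lem}\label{lem:dichotomy}
Let $(B^0,I^0)$ be a $\tau^0$-state for some $\tau^0$, and let $A\subseteq B^0$ be a box.
Let $V$ be a halfspace and let $\tau\ge\theta$.
Then at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a $\tau$-state $(B^*,I)$ with $B^*\subseteq A\cap V$.
\item[(ii)] There are a subspace $U$ with $\dim U<t$ and a product set $A'$, obtained from $A$ by deleting measure at most $(n+1)\tau$ from each side outside $I^0$, such that no point of $A'\cap V$ passes $U$.
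\end{enumerate}
\end{lem}
\begin{proof}
Write the affine function that defines $V$ as $g(x)=\sum_jg_j(x_j)$.
For each $j\notin I^0$, apply Lemma~\ref{lem:core} to $A_j$ and $g_j$.
This gives sets $\core_j(z)$ and a subset $A_j'\subseteq A_j$.
For $j\in I^0$ the side $A_j$ is a single point $z$, and we put $A_j'=\core_j(z)=A_j$.
Let $A'=\prod_jA'_j$.
If $A'$ is empty then (ii) holds with $U=\{0\}$, so assume that it is not.

Let $C_j$ be the smallest of the sets $\core_j(z)$ with $z\in A_j'$.
Put $C=\prod_jC_j$ and $U=Z(C)$.
The sides of $C$ outside $I^0$ are $\tau$-robust, so $\dim U<t$ by Lemma~\ref{lem:rank}.
If no point of $A'\cap V$ passes $U$, then (ii) holds.

Otherwise let $x\in A'\cap V$ pass $U$, and put $B=\prod_j\core_j(x_j)$.
Then $x\in B$.
Every $x'\in B$ has $g_j(x_j')\ge g_j(x_j)$ for all $j$, so $B\subseteq A\cap V$.
Since $C\subseteq B$, we have $Z(B)\subseteq Z(C)=U$, and so $x$ passes $Z(B)$.
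The sides of $B$ outside $I^0$ are $\tau$-robust, and Lemma~\ref{lem:closure} gives (i).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Call a line $L$ \emph{safe} on a box $A$ if there is a subspace $U$, with $\dim U\le t$, such that every point of $A$ that passes $U$ obeys $L$.
A line that is safe on $A$ is safe on every box contained in $A$.

Fix a refutation.
For a node $v$, let $S_v$ and $\ell_v$ be the numbers of nodes and of leaves in the subtree rooted at $v$, and put
\[
  \Phi(v)=S_v\,(n+1)^{1+\log\ell_v}.
\]

\medskip\noindent
\textbf{Claim.}
If $\tau\ge\theta\,\Phi(v)$, then there is no $\tau$-state $(B,I)$ such that all lines available at $v$ are safe on $B$.

\medskip\noindent
\emph{Proof of Claim.}
We use induction on $S_v$.
Suppose that $(B,I)$ is such a state.
Walk from $v$ to a leaf, and at each branching node move to a child with at least as many leaves as its sibling.
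We maintain a box $A\subseteq B$, initially $A=B$, on which all lines available at the current node are safe.

Give each inference node on the walk the weight $w=1$.
Give each branching node on the walk the weight $w=S_{v'}$, where $v'$ is the child that we do not visit.
These weights sum to at most $S_v$.
At a node of weight $w$ we will apply Lemma~\ref{lem:dichotomy} to the state $(B,I)$ and the current box $A$, with parameter
\[
  \tau'=\frac{\tau w}{(n+1)S_v}\ \ge\ \theta\,w\,(n+1)^{\log\ell_v}\ \ge\ \theta.
\]
We will show that outcome (i) is impossible, and then replace $A$ by $A'$.
Over the whole walk, each side outside $I$ loses measure at most $\tau$.
The sides of $A$ therefore always have the same affine hulls as those of $B$, and so $A$ remains a free box.

\smallskip
\emph{Inference nodes.}
Suppose that $L$ is inferred from $L_1$ and $L_2$, and let $V$ be the halfspace of vectors that violate $L$.
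Let $U_1$ and $U_2$ witness that $L_1$ and $L_2$ are safe on $A$, and let $U_3$ be the subspace from Lemma~\ref{lem:sound}(a).
The sum $U_1+U_2+U_3$ has dimension at most $2t+3\le3t$.
In outcome (i), Lemma~\ref{lem:solve} gives a point of $A\cap V$ that passes this sum.
This point obeys $L_1$ and $L_2$ and violates $L$, contrary to Lemma~\ref{lem:sound}(a).
So outcome (ii) holds, and it says that $L$ is safe on $A'$.

\smallskip
\emph{Branching nodes.}
Let $L$ label the edge that we follow, and let $L'$ label the edge to the other child $v'$.
Let $V$ be the halfspace of vectors that obey $L'$.
Since $\ell_{v'}\le\ell_v/2$, we have
\[
  \tau'\ge\theta\,S_{v'}(n+1)^{\log\ell_v}\ge\theta\,\Phi(v').
\]
In outcome (i) we get a $\tau'$-state whose box lies in $A\cap V$.
All lines available at $v'$ are safe on this box, contrary to the induction hypothesis.
So outcome (ii) holds: there is a subspace $U$ with $\dim U<t$ such that no point of $A'$ that passes $U$ obeys $L'$.
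Add to $U$ the check from Lemma~\ref{lem:sound}(b).
The resulting subspace has dimension at most $t$, and it shows that $L$ is safe on $A'$.

\smallskip
When the walk reaches a leaf, the line $0\ge1$ is safe on $A$.
This means that no point of $A$ passes a certain subspace of dimension at most $t$.
But $A$ is free, so this contradicts Lemma~\ref{lem:solve}, and the claim is proved.

\medskip
It remains to give a state for the root.
Let $\Omega_j$ be the set of $x_j\in\{0,1\}^{n_j}$ of weight at most $pn_j$, and let $\Omega=\prod_j\Omega_j$.
Every point of $\Omega$ obeys all the lines of $\SD_q(H,s,p)$, so these lines are safe on $\Omega$.

By Chebyshev's inequality, $\mu(\Omega_j)\ge1-2/(pn_j)\ge1-p/8$.
After we delete measure at most $p/8$ from $\Omega_j$, the remaining set has measure greater than $1-p/2$.
By Fact~\ref{fact:codim}, its affine hull is all of $\F_q^{n_j}$.
Thus $\Omega_j$ is $(p/8)$-robust, and $\supp_\Omega(u)=\{j:u^TH_j\ne0\}$.
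By Definition~\ref{def:design} in dimension one, this support has size at least $\delta K\ge3Rt$ for every $u\ne0$.
So $\Gamma(\Omega)=\{0\}$, the box $\Omega$ is free, and $(\Omega,\emptyset)$ is a $(p/8)$-state.

Applying the claim at the root gives $p/8<\theta\,S\,(n+1)^{1+\log\ell}$, which proves the theorem. \qed

\section{Lower Bounds for Random Codes}

To apply Theorem~\ref{thm:main} we need to know that random matrices are designs.
This follows from a standard union bound.

\begin{lem}\label{lem:random}
Let $0<\gamma<1$ and $r\le(1-\gamma)n$.
Partition $[n]$ into $K\le\gamma n/8$ blocks of size $b$ or $b+1$, where $b=\lfloor n/K\rfloor$, and let $t\le b$.
Then a uniformly random $H\in\F_q^{r\times n}$ is a $(\gamma/4,t)$-design with probability at least $1-n2^{-\gamma n/8}$.
\end{lem}
\begin{proof}
Put $\delta=\gamma/4$.
Fix a subspace $U$ of dimension $k$, where $1\le k\le t$, and let $M$ be a $k\times r$ matrix whose rows are a basis of $U$.
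The matrices $MH_j$ are independent and uniformly distributed, and $MH_j$ has rank $\dim(U^TH_j)$.

A $k\times n_j$ matrix of rank $\rho_j$ is the product of a $k\times\rho_j$ matrix and a $\rho_j\times n_j$ matrix.
So $MH_j$ has rank $\rho_j$ with probability at most
\[
  q^{\rho_j(k+n_j)-kn_j}\le q^{3b\rho_j-kn_j}.
\]
Since $bK\le n$, a given sequence of ranks with $\sum_j\rho_j<\delta Kk$ occurs with probability at most $q^{(3\delta-1)kn}$.
There are at most $(k+1)^K\le2^{kK}$ sequences of ranks, and at most $q^{(1-\gamma)kn}$ subspaces of dimension $k$.
Hence the design property fails in dimension $k$ with probability at most
\[
  \big(2^Kq^{-\gamma n/4}\big)^k\le2^{-\gamma n/8}.
\]
Summing over $k\le t\le n$ completes the proof.
\end{proof}

\begin{thm}\label{thm:random}
Fix $0<\gamma<1$, $0<p\le1$ and $0<\varepsilon<1/2$.
Let $q\le n^{1/2-\varepsilon}$ be prime, let $r\le(1-\gamma)n$, and let $H\in\F_q^{r\times n}$ be uniformly random.
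With probability $1-2^{-\Omega(n)}$, the following holds for every $s\in\F_q^r$.
Every Cutting Planes refutation of $\SD_q(H,s,p)$ has size $2^{\Omega(\sqrt{n/R})}$, and every branch-and-cut refutation has size $2^{\Omega(\sqrt{n/R}/\log n)}$.
\end{thm}
\begin{proof}
Put
\[
  \delta=\gamma/4,\qquad t=\Big\lfloor\sqrt{\delta n/(32R)}\Big\rfloor,\qquad K=\lceil16Rt/\delta\rceil.
\]
Then $t=n^{\Omega(1)}$ and $Kt\le32Rt^2/\delta\le n$.
So for large $n$ we have $\lfloor n/K\rfloor\ge t\ge16/p^2$ and $K\le\gamma n/8$.
By Lemma~\ref{lem:random}, the matrix $H$ is a $(\delta,t)$-design with probability $1-2^{-\Omega(n)}$.
In that case Theorem~\ref{thm:main} shows that every refutation of size $S$ with $\ell$ leaves has
\[
  \log S+(1+\log\ell)\log(n+1)=\Omega(t).
\]
For Cutting Planes we have $\ell=1$, and in general $\ell\le S$.
\end{proof}

\subsection{Binary Codes and Noisy Parities}

For $q=2$ we have $R=1$, and we obtain our main result.

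\begin{thm}\label{thm:binary}
Fix $0<p<1/2$ and $0<\rho<1$.
Let $r=\lfloor\rho n\rfloor$, and let $H\in\F_2^{r\times n}$ be uniformly random.
With probability $1-2^{-\Omega(n)}$, for every $s$, refuting $\SD_2(H,s,p)$ requires size $2^{\Omega(\sqrt n)}$ in Cutting Planes and size $2^{\Omega(\sqrt n/\log n)}$ in branch-and-cut.
If $h(p)<\rho$ and $s$ is uniformly random, then the system has no integer solution with probability $1-2^{-\Omega(n)}$.
\end{thm}
\begin{proof}
The lower bounds follow from Theorem~\ref{thm:random} with $\gamma=1-\rho$.
There are at most $2^{h(p)n}$ vectors of weight at most $pn$, and each has syndrome $s$ with probability $2^{-r}$.
\end{proof}

Noisy parities are usually written with the secret $z$ and the noise $e$ as separate variables.
For $G\in\F_2^{m\times d}$ and $s\in\F_2^m$, the system
\begin{equation}\label{eq:lpn}
  Gz+e-2y=s,\qquad 0\le z_i\le1,\qquad 0\le e_i\le1,\qquad \sum_{i=1}^me_i\le\lfloor\eta m\rfloor
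\end{equation}
says that some $z$ satisfies all but an $\eta$ fraction of the equations $Gz=s$ over $\F_2$.
Here $(z,e)$ plays the role of $x$ in Definition~\ref{def:proof}.

\begin{cor}\label{cor:lpn}
Fix $0<\eta<1/2$ and an integer $c>1/(1-h(\eta))$.
Let $m=cd$, and let $G$ and $s$ be uniformly random.
With probability $1-2^{-\Omega(d)}$, the system \eqref{eq:lpn} has no integer solution, and refuting it requires size $2^{\Omega(\sqrt d)}$ in Cutting Planes and size $2^{\Omega(\sqrt d/\log d)}$ in branch-and-cut.
\end{cor}
\begin{proof}
A solution exists with probability at most $2^{d+h(\eta)m-m}=2^{-\Omega(d)}$.

Put $n=d+m$, $H=[\,G\mid \mathrm{Id}_m\,]$ and $p=\eta c/(c+1)$.
The last line of \eqref{eq:lpn} follows by one inference from the weight constraint of $\SD_2(H,s,p)$, and the other lines of the two systems are the same.
It is therefore enough to prove the lower bounds for $\SD_2(H,s,p)$.

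Let $[\,M\mid N\,]$ be a uniformly random $m\times n$ matrix, with $N$ square.
The matrix $N$ is invertible with probability at least $1/4$.
Conditioned on this event, $N^{-1}[\,M\mid N\,]$ has the same distribution as $H$.
Invertible row operations preserve the design property.
So $H$ fails to be a design with at most four times the probability given by Lemma~\ref{lem:random}, and the proof of Theorem~\ref{thm:random} applies with $\gamma=1/(c+1)$.
\end{proof}

\subsection{Odd Primes}

When $q$ is odd, the requirement that the unknowns be Boolean already makes a random system unsatisfiable.
We may then take $p=1$, so that the weight constraint is redundant.

\begin{thm}\label{thm:odd}
Fix $0<\gamma<1$ and $0<\varepsilon<1/2$.
Let $q\le n^{1/2-\varepsilon}$ be an odd prime, and let
\[
  (1+\gamma)\,n/\log q\ \le\ r\ \le\ (1-\gamma)\,n.
\]
Let $H\in\F_q^{r\times n}$ and $s\in\F_q^r$ be uniformly random.
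With probability $1-2^{-\Omega(n)}$, the system $Hx\equiv s\pmod q$ has no solution in $\{0,1\}^n$, and refuting $\SD_q(H,s,1)$ requires size
\[
  2^{\Omega\left(\sqrt n/(q\sqrt{\log n})\right)}\ \text{ in Cutting Planes,}\qquad
  2^{\Omega\left(\sqrt n/(q\log^{3/2}n)\right)}\ \text{ in branch-and-cut.}
\]
\end{thm}
\begin{proof}
A Boolean solution exists with probability at most $2^nq^{-r}\le2^{-\gamma n}$.
The lower bounds follow from Theorem~\ref{thm:random}, since $R=O(q^2\log n)$.
\end{proof}

\end{document}
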